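\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\go{\omega}
\def\gs{\sigma}
\def\gg{\gamma}
\def\eps{\varepsilon}
\def\pp{\partial}
\def\proofend{\hspace*{\fill}$\Box$\medskip}

\begin{document}

\title[Below Ma\~n\'e's critical value]{Displaceability and contact type below Ma\~n\'e's critical value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain three results on twisted cotangent bundles of closed manifolds.
\begin{itemize}
\item A sublevel set of a Tonelli Hamiltonian is stably displaceable if and only if its energy is below Ma\~n\'e's critical value. No stabilization is needed if the base has Euler characteristic zero and dimension at least $4$.
\item The Weinstein conjecture holds in the whole region below the critical value, and hence everywhere if the magnetic field is not exact and the fundamental group is amenable.
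\item The contact type conjecture for exact magnetic flows fails on every closed manifold of dimension at least $3$.
\end{itemize}
The first two results come from one observation. After stabilization, the graph of a contractible loop is an embedded circle, and if the loop has negative action, then dragging a vertical circle onto this graph yields a displacement.
\end{abstract}

\maketitle

\section{Results}

\noindent
Let $N$ be a closed connected manifold of dimension $n\ge2$, and let $\gs$ be a closed $2$-form on $N$. We endow $\pi\colon T^*N\to N$ with the symplectic form
\[
\go_\gs=d\lambda+\pi^*\gs,\qquad \lambda=p\,dq,
\]
and define Hamiltonian vector fields by $\go_\gs(X_F,\cdot)=-dF$. A compact set $K\subset T^*N$ is {\it displaceable} if some compactly supported Hamiltonian diffeomorphism maps it into its complement. Write $S^1=\RR/\ZZ$, and let $(x,y)$ be canonical coordinates on $T^*S^1$. The set $K$ is {\it stably displaceable} if $K\times\{y=0\}$ is displaceable in $T^*N\times T^*S^1$.

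Let $H\colon T^*N\to\RR$ be a {\it Tonelli Hamiltonian}: it is smooth, and on each fibre it is superlinear with positive definite Hessian. The main example is $H=\frac12|p|^2$, which describes a charge in the magnetic field $\gs$. Set $D_k=\{H\le k\}$. {\it Ma\~n\'e's critical value} is
\[
c\,=\,c(H,\gs)\,=\,\inf_\theta\,\sup_{q\in\widetilde N}H(q,-\theta_q)\,\in\,\RR\cup\{\infty\}.
\]
Here $H$ and $\gs$ are lifted to the universal cover $\widetilde N$, the infimum is over the primitives $\theta$ of $\gs$ on $\widetilde N$, and $\inf\emptyset=\infty$. The main theorem is

\begin{theorem}\label{t:1}
The set $D_k$ is stably displaceable if and only if $k<c$. In that case $D_k\times\{|y|\le R\}$ is displaceable for every $R\ge0$.
\end{theorem}

Frauenfelder and Schlenk \cite{FS} showed by means of Hofer's geometry that displaceability creates closed orbits. They applied this to $H=\frac12|p|^2$ and $\gs\ne0$ at small energies, where displaceability follows from theorems of Polterovich \cite{P} and Laudenbach--Sikorav \cite{LS}, after a stabilization by $T^*S^1$ that goes back to Macarini \cite{Mac}. Later Cieliebak, Frauenfelder and Paternain \cite{CFP} proposed that displaceability is lost exactly at $c$, and they confirmed this in homogeneous examples. Non-displaceability above $c$ was proved for mechanical Hamiltonians in \cite{CFP}, under a curvature assumption, and by Merry \cite{Me2} for all $N$.

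The new part of Theorem~\ref{t:1} is displaceability up to $c$. To our knowledge it was known only for small energies, for sublevel sets that do not project onto $N$ (see \cite{C}), and for special systems \cite{BP,CFP,GK}.

We use the stabilization of \cite{FS} for a different purpose. There the extra circle makes the Euler characteristic vanish. Here it also serves as a time axis, along which any loop in $N$ becomes embedded. The use of closed orbits of a vector field to solve a differential inequality is due to Sullivan \cite{Su}. When $\gs$ does not vanish on $\pi_2(N)$, our construction is a geometric counterpart of the vanishing theorems for twisted symplectic homology in \cite{R,AFO,GM}.

We turn to three related questions.

\bigskip\noindent
{\bf 1. Displacement without stabilization}

\smallskip\noindent
If $\chi(N)\neq0$, then a set containing a section of $T^*N$ is not displaceable for topological reasons. The expectation in \cite{CFP} is that below $c$ there is no other obstruction.

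\begin{theorem}\label{t:2}
Assume that $\chi(N)=0$ and $n\ge4$. Then $D_k$ is displaceable if and only if $k<c$.
\end{theorem}

This covers, for instance, all manifolds of odd dimension at least $5$. The proof turns homotopies of links into isotopies, and it does not settle the unstabilized question for $n=2,3$. Theorem~\ref{t:1} has no such restriction.

\bigskip\noindent
{\bf 2. Closed characteristics}

\smallskip\noindent
By a hypersurface we mean a closed connected orientable submanifold of codimension $1$. It is {\it of contact type} if it is transverse to a Liouville vector field defined near it, and {\it of restricted contact type} if this field can be defined on all of $T^*N$. The creation mechanism of \cite{FS}, in the quantitative form of \cite{S}, turns Theorem~\ref{t:1} into

\begin{corollary}\label{c:1}
Every compact subset of $\{H<c\}$ has finite $\pi_1$-sensitive Hofer--Zehnder capacity. For any embedding $S\times\,]-1,1[\,\to\{H<c\}$ that thickens a hypersurface $S$, almost every $S\times\{\eps\}$ carries a closed characteristic that is contractible in $T^*N$. So does every hypersurface of contact type in $\{H<c\}$.
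\end{corollary}

One has $c=\infty$ whenever $\gs$ has no bounded primitive on $\widetilde N$. This happens if $\gs|_{\pi_2(N)}\ne0$, and also if $\gs$ is not exact and $\pi_1(N)$ is amenable, see \cite{CFP}. In these cases {\it every} compact subset of $(T^*N,\go_\gs)$ is stably displaceable, and the Weinstein conjecture holds in $(T^*N,\go_\gs)$.

For the level sets of $H$ itself, almost existence below $c$ is known by variational methods \cite{C,Me1,AB}. The hypersurfaces in Corollary~\ref{c:1} need not be fibrewise convex. Finiteness of the capacity was proved by Ginzburg--Kerman \cite{GK} for tori and by Groman--Merry \cite{GM} for $\gs|_{\pi_2(N)}\ne0$.

\bigskip\noindent
{\bf 3. The contact type conjecture}

\smallskip\noindent
Let $H=\frac12|p|^2$ and let $\gs\ne0$ be exact, so that $0<c<\infty$. The {\it contact type conjecture} asserts that, if $N$ is not the $2$-torus, no level $\{H=k\}$ with $0<k<c$ is of contact type. We refer to \cite{A,DMS} for its history. It was proved for surfaces by Contreras, Macarini and Paternain \cite{CMP}, and for a class of systems in all dimensions by Deschamps, Maier and Stalljohann \cite{DMS}.

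\begin{theorem}\label{t:3}
Every closed connected manifold $N$ of dimension at least $3$ carries a Riemannian metric and an exact $2$-form $\gs\ne0$, supported in a ball, with the following property. There is $k_0\in\,]0,c[$ such that $\{\frac12|p|^2=k\}$ is of restricted contact type in $(T^*N,\go_\gs)$ for all $k\in\,]0,k_0[$.
\end{theorem}

The proof is independent of Theorem~\ref{t:1}. By Corollary~\ref{c:1}, each of these levels carries a contractible closed orbit.

Our model is a left-invariant exact magnetic field on a Sol-manifold. Magnetic flows on these manifolds are studied in \cite{BP,CFP,MS2}, and we claim no novelty for the homogeneous case. The point is to implant the model into a ball, which we do with the attractor used by Franks--Williams \cite{FW}. The idea of building Liouville domains from hyperbolic dynamics is taken from Mitsumatsu \cite{Mi} and Huang \cite{Hu}.

\section{Proofs}

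\noindent
We start with two lemmas. Let $L\colon TN\to\RR$ be the Legendre transform of $H$. Then
\begin{equation}\label{e:fenchel}
p(v)\le L(q,v)+k\qquad\text{for all }(q,p)\in D_k\text{ and }v\in T_qN .
\end{equation}
A {\it capping} of a smooth loop $\gg\colon\RR/T\ZZ\to N$ is a smooth map $u\colon[0,1]\times S^1\to N$ with $u(0,\cdot)$ constant and $u(1,t)=\gg(Tt)$. Cylinders with coordinates $(s,t)$ are oriented by $ds\wedge dt$. Set
\[
A_k(\gg,u)=\int_0^T\bigl(L(\gg,\dot\gg)+k\bigr)\,dt+\int u^*\gs .
\]
Passing to the $m$-fold iterate multiplies $A_k$ by $m$. The first lemma is the standard description of $c$ by loops \cite{CIPP,FM}.

\begin{lemma}\label{l:loop}
If $k<c$, then $A_k$ is unbounded from below.
\end{lemma}

\noindent{\it Proof:}
It is enough to find one negative value. If $\gs|_{\pi_2(N)}\ne0$, add spheres to a capping. Otherwise $\gs=d\theta$ on $\widetilde N$. Suppose that $A_k\ge0$. By Stokes' theorem and smoothing, the integral of $L+\theta+k$ over every piecewise smooth loop in $\widetilde N$ is then non-negative.

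Let $f(q)$ be the infimum of this integral over all paths, of any duration, from a fixed point to $q$. Then $f$ is finite, and $f(q')-f(q)$ is at most the integral over any path from $q$ to $q'$. Hence $f$ is locally Lipschitz, and $H(q,df-\theta)\le k$ almost everywhere. Since $H$ is fibrewise convex, for each $\eps>0$ one can mollify $f$ to a smooth function with $H(q,df-\theta)\le k+\eps$ everywhere \cite{FM}. Thus $c\le k$, a contradiction.
\proofend

Now let $Q$ be a closed manifold with a closed $2$-form $\tau$, and let $K\subset(T^*Q,\go_\tau)$ be compact. For a smooth loop $\ell$ in $Q$, let $m_K(\ell)\in[-\infty,\infty[$ be the infimum of $\int a(t)\,dt$ over the continuous functions $a$ satisfying
\[
p(\dot\ell(t))\le a(t)\qquad\text{whenever }(\ell(t),p)\in K .
\]
This number is invariant under orientation preserving reparametrization. We write $\bar\ell$ for the reversed loop.

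\begin{lemma}\label{l:disp}
Let $Y$ be a nowhere vanishing vector field and $G$ a smooth function on $Q$. Assume that $dG(Y)\le0$, with equality only on finitely many closed orbits $\ell_1,\dots,\ell_j$ of $Y$. Assume also that there is an isotopy $\psi_s$ of $Q$ with $\psi_0=\operatorname{id}$ such that
\begin{equation}\label{e:crit}
m_K(\psi_1\circ\ell_i)+m_K(\bar\ell_i)+\int z_i^*\tau<0\qquad\text{for all }i,
\end{equation}
where $z_i(s,t)=\psi_s(\ell_i(t))$. Then $K$ is displaceable.
\end{lemma}

\noindent{\it Proof:}
Let $X_s$ generate $\psi_s$, and put
\[
\beta_s=\int_0^s\psi_r^*(\iota_{X_r}\tau)\,dr,\qquad
\Psi_s(q,p)=\bigl(\psi_s(q),\,(p-\beta_s)\circ(d_q\psi_s)^{-1}\bigr).
\]
Then $\Psi_s^*\lambda=\lambda-\pi^*\beta_s$. If $\Xi_s$ generates $\Psi_s$, differentiation in $s$ gives $\mathcal L_{\Xi_s}\lambda=-\pi^*\iota_{X_s}\tau$. By Cartan's formula,
\[
\iota_{\Xi_s}\go_\tau=-d\bigl(\lambda(\Xi_s)\bigr).
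\]
So $\Psi_s$ is a Hamiltonian isotopy. Moreover $\int_{\ell_i}\beta_1=\int z_i^*\tau$.

By \eqref{e:crit} there are continuous functions $a_i,b_i$ such that $p(d\psi_1\dot\ell_i)\le a_i$ on $K$ over $\psi_1\circ\ell_i$, such that $-p(\dot\ell_i)\le b_i$ on $K$ over $\ell_i$, and such that
\[
\int\bigl(a_i+b_i+\beta_1(\dot\ell_i)\bigr)\,dt<0 .
\]
A continuous periodic function with negative integral lies strictly below a smooth one with integral zero. The orbits $\ell_i$ are disjoint embedded circles, so there is $h\in C^\infty(Q)$ with
\[
dh(Y)>a_i+b_i+\beta_1(Y)\qquad\text{along each }\ell_i .
\]
Let $\mathcal P$ be the compact set of triples $(q,p,p')$ with $(q,p)\in K$ and $(\psi_1(q),p')\in K$. The continuous function
\[
w(q,p,p')=p(Y)+dh(Y)-\beta_1(Y)-p'(d\psi_1Y)
\]
on $\mathcal P$ is positive when $q$ lies on some $\ell_i$. On the compact set $\{w\le0\}$ the function $-dG(Y)$ therefore has a positive lower bound. Hence, for $\Lambda>0$ large enough,
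\begin{equation}\label{e:pos}
w-\Lambda\,dG(Y)>0\qquad\text{on }\mathcal P .
\end{equation}

Put $f=h-\Lambda G$ and $\Phi(q,p)=\Psi_1(q,p+df)$. Translation by $df$ is the time-one map of $-f\circ\pi$, so $\Phi$ is the end point of a Hamiltonian isotopy. Suppose that $(q,p)\in K$ and $\Phi(q,p)=(\psi_1(q),p')\in K$. Then $p'\circ d\psi_1=p+df-\beta_1$. Evaluating on $Y$ gives $w-\Lambda\,dG(Y)=0$, against \eqref{e:pos}. Thus $\Phi(K)\cap K=\emptyset$. Finally, cut off the Hamiltonian outside a neighbourhood of the compact set swept out by $K$.
\proofend

\noindent{\it Proof of Theorem~\ref{t:1}:}
Let $Q=N\times S^1$, and let $\tau$ be the pull-back of $\gs$.

\smallskip\noindent
{\bf Case 1.} $k<c$. Let $K=D_k\times\{|y|\le R\}$. By Lemma~\ref{l:loop} there is a capped loop $(\gg,u)$, of some period $T$, with $A_k(\gg,u)<-2R$. Put $q_0=u(0,\cdot)$.

The circles $t\mapsto(u(s,t),t)$ are graphs over $S^1$ and hence embedded. Using a partition of unity, choose vector fields $X_s$ on $Q$ that are tangent to the slices $N\times\{x\}$ and equal to $\pp_su(s,t)$ at $(u(s,t),t)$. The isotopy $\psi_s$ they generate preserves $x$, and $\psi_s(q_0,t)=(u(s,t),t)$.

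For $q\in N$ let $\ell_q(t)=(q,t)$, and write $\psi_s(q,t)=(u_q(s,t),t)$ and $\gg_q=u_q(1,\cdot)$. Clearly $m_K(\bar\ell_q)\le R$. Applying \eqref{e:fenchel} to $v=\dot\gg_q/T$, we find that the left side of \eqref{e:crit} for the circle $\ell_q$ is at most
\[
\int_0^1T\bigl(L(\gg_q,\dot\gg_q/T)+k\bigr)\,dt+\int u_q^*\gs+2R .
\]
This expression is continuous in $q$, and at $q_0$ it equals $A_k(\gg,u)+2R<0$. So it is negative on a neighbourhood $U$ of $q_0$.

Choose a Morse function $G$ on $N$ with all its critical points in $U$. It is obtained by composing any Morse function with a suitable diffeomorphism. The field $Y=\pp_x-\nabla G$ on $Q$ has no zeros, and $dG(Y)=-|\nabla G|^2$ vanishes only on the closed orbits $\ell_q$ with $q$ critical. By Lemma~\ref{l:disp}, $K$ is displaceable.

\smallskip\noindent
{\bf Case 2.} $k\ge c$. For mechanical Hamiltonians see \cite{Me2}. We give a short argument for general $H$, based on the following fact \cite{V,MVZ}.

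\smallskip
{\it Let $Q'$ be a closed connected manifold, let $F$ be a compactly supported time-dependent Hamiltonian on $(T^*Q',d\lambda)$, and let $f\in C^\infty(Q')$. Then $F$ has an orbit $z$ from the zero section to the graph of $df$ such that}
\begin{equation}\label{e:minmax}
\Bigl|\int_0^1\bigl(\lambda(\dot z)-F_t(z)\bigr)\,dt-f(\pi z(1))+\max f\Bigr|\le\max|F| .
\end{equation}
This orbit realizes the lowest min-max value of $S-f$, where $S$ is a generating function for the image of the zero section. That value equals $-\max f$ when $F=0$ and is $1$-Lipschitz in $F$.

\smallskip
Suppose that a compactly supported Hamiltonian $F$ displaces $D_k\times\{y=0\}$. It then also displaces $D_{k'}\times\{|y|\le\delta\}$ for some $k'>c$ and $\delta>0$. Choose a primitive $\theta$ on $\widetilde N$ with $\sup H(q,-\theta_q)<k'$. In particular $\theta$ is bounded.

Lift everything to $\widetilde Q=\widetilde N\times\RR$, with a lifted metric, and use the fibre coordinate $P=p+\theta$. In this coordinate the symplectic form is the standard one. The lift $\widetilde F$ displaces $\{|P|\le\eps\}$ for some $\eps>0$. It is supported in $\{|P|\le\rho\}$ for some $\rho$, and the projections of its orbits to $\widetilde Q$ have speed at most some $v$.

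Choose a compactly supported $f\ge0$ on $\widetilde Q$ with
\[
|df|\le\eps,\qquad\max f>\rho v+2\max|F| .
\]
Let $\zeta\colon\widetilde Q\to[0,1]$ be compactly supported and equal to $1$ on the $(v+1)$-neighbourhood of $\operatorname{supp}f$. The Hamiltonian $\zeta(q)\widetilde F$ is again supported in $\{|P|\le\rho\}$ and has base speed at most $v$. The action integral of each of its orbits is thus at most $\rho v+\max|F|$ in absolute value.

Apply \eqref{e:minmax} to $\zeta\widetilde F$ and $f$ on the double $Q'$ of a compact connected domain containing $\operatorname{supp}\zeta$ in its interior. The resulting orbit satisfies $f(\pi z(1))>0$. It therefore stays over the interior of $\{\zeta=1\}$ and is an orbit of $\widetilde F$. Both of its ends lie in $\{|P|\le\eps\}$, a contradiction.
\proofend

\noindent{\it Proof of Theorem~\ref{t:2}:}
Displaceable sets are stably displaceable, so by Theorem~\ref{t:1} we may assume $k<c$. Let $K=D_k$.

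By Asimov's theorem \cite{As}, a closed manifold of dimension at least $4$ with $\chi=0$ carries a Morse--Smale vector field $Y$ without zeros. By Meyer's theorem \cite{Mey}, there is a smooth function $G$ with $dG(Y)<0$ off the finitely many closed orbits $\ell_1,\dots,\ell_j$ of $Y$.

Fix $(\gg,u)$ with $A_k(\gg,u)<0$. Insert into $\ell_i$ a detour consisting of a fixed path from $\ell_i(0)$ to $\gg(0)$, the $m$-fold iterate of $\gg$, and the reversed path. Call the resulting loop $\ell_i'$. The $m$-fold iterate of $u$ provides a homotopy $z_i$ from $\ell_i$ to $\ell_i'$ with
\[
\int\bigl(L(\ell_i',\dot\ell_i')+k\bigr)\,dt+\int z_i^*\gs=mA_k(\gg,u)+O(1).
\]
Fix $m$ so large that the sum of this number and $m_K(\bar\ell_i)$ is negative for all $i$. These strict inequalities survive smoothing the corners and subsequent small perturbations.

Parametrize each $\ell'_i$ linearly by the domain of $\ell_i$. In a generic one-parameter family of maps from a union of circles to $N$, double points occur in dimension $3-n$ and non-immersed points in dimension $2-n$. Since $n\ge4$, a small perturbation, fixed at $s=0$, makes the $z_i$ an isotopy of the link $\ell_1\cup\dots\cup\ell_j$. Extend it to an isotopy $\psi_s$ of $N$. By \eqref{e:fenchel}, condition \eqref{e:crit} holds, and Lemma~\ref{l:disp} applies.
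\proofend

\noindent{\it Proof of Corollary~\ref{c:1}:}
The manifold $(T^*N,\go_\gs)$ is tame \cite{CGK}. Its first Chern class vanishes on $\pi_2$, since the fibres form a Lagrangian distribution. For such manifolds, \cite[Theorem~1.1]{S} bounds the $\pi_1$-sensitive Hofer--Zehnder capacity of a set by four times its stable displacement energy. A compact subset of $\{H<c\}$ has a neighbourhood contained in some $D_k$ with $k<c$, so this bound is finite by Theorem~\ref{t:1}.

Finiteness of this capacity for a thickening gives contractible closed characteristics on almost all of its levels \cite{MS1}. We apply this to relatively compact subintervals of $]-1,1[$. For a hypersurface of contact type, take the thickening defined by the Liouville flow, which maps closed characteristics to closed characteristics.
\proofend

\noindent{\it Proof of Theorem~\ref{t:3}:}
We construct a Liouville field that is tangent to the zero section and repels from it. The metric is chosen last.

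\smallskip\noindent
{\bf Step 1. An attractor in $\RR^n$.}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T^2$. In linear eigencoordinates, $A(\xi,\eta)=(\mu\xi,\eta/\mu)$ with $\mu>1$. Let $\kappa\ge0$ be a non-increasing smooth function of $\xi^2+\eta^2$, supported in a small disc about $0$ and equal to $\frac32\log\mu$ near $0$. Let $\varphi$ be the time-one map of $\kappa\,\eta\,\pp_\eta$, and put $f=A\circ\varphi$. Since $\pp_\eta(\kappa\eta)\le\frac32\log\mu$, we have
\begin{equation}\label{e:DA}
f^*d\xi=\mu\,d\xi,\qquad df(\pp_\eta)=\nu\,\pp_\eta\quad\text{with }0<\nu\le\mu^{1/2}.
\end{equation}
Near $0$ the map $f$ is $(\xi,\eta)\mapsto(\mu\xi,\mu^{1/2}\eta)$, so $0$ is a source.

On the mapping torus
\[
T^2\times\RR\,\big/\,(z,r+\log\mu)\sim(f(z),r)
\]
the vector field $\pp_r$ and the forms $dr$ and $\theta=e^r d\xi$ are well defined. The closed orbit of $\pp_r$ through $0$ is repelling. Remove an open tubular neighbourhood of it whose boundary is transverse to $\pp_r$, and call the rest $W_3$. As $f$ is isotopic to $A$ relative to $0$, the manifold $W_3$ is the exterior of the figure-eight knot. Hence it embeds in $\RR^3$.

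Let $W\subset\RR^n$ be $W_3\times D^{n-3}$ with its corners rounded, and let $Z=\pp_r-w\cdot\pp_w$, where $w\in D^{n-3}$. Then $Z$ points strictly inward along $\pp W$. On $W$ we have
\begin{equation}\label{e:W}
d\theta=dr\wedge\theta,\qquad dr(Z)=1,\qquad\theta(Z)=0,\qquad\iota_Zd\theta=\theta .
\end{equation}
The flow $\phi_t$ of $Z$ preserves the subbundle $E=\ker\theta\cap\ker dr$, which is spanned by $\pp_\eta$ and the $w$-directions. By \eqref{e:DA},
\begin{equation}\label{e:E}
\|d\phi_t|_E\|\le Ce^{t/2}\qquad\text{on }W\text{ for }t\ge0 .
\end{equation}

\smallskip\noindent
{\bf Step 2. Extension to $N$.}
Embed $W$ in a ball in $N$. In flow coordinates $\pp W\times[0,\delta[$ on an inner collar, \eqref{e:W} gives $Z=\pp_s$ and $\theta=e^s\theta_\pp$, where $\theta_\pp=\theta|_{\pp W}$. Extend these coordinates to an outer collar $\pp W\times[-2,0]$ within the ball.

Choose a smooth function $a(s)$ that equals $1$ near $0$, is positive for $s>-1$, vanishes for $s\le-1$, and equals $(s+1)^2e^{-1/(s+1)}$ just to the right of $-1$. Put
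\[
b(s)=\exp\int_0^s\frac{ds'}{a(s')}\quad\text{for }s>-1,\qquad b(s)=0\quad\text{for }s\le-1 .
\]
Just to the right of $-1$, the function $b$ is a multiple of $\exp(-e^{1/(s+1)})$. So $b$ is smooth, and $ab'=b$.

Set $Z=a\,\pp_s$ and $\theta=b\,\theta_\pp$ on the outer collar, and extend both by zero. With $\gs=d\theta\ne0$ we then have
\begin{equation}\label{e:glob}
\iota_Z\gs=\theta\qquad\text{on }N .
\end{equation}
At each zero of $Z$, both $Z$ and $\theta$ vanish to infinite order. Every other point flows into $W$ and stays there.

\smallskip\noindent
{\bf Step 3. The Liouville field.}
Choose a vector field $U$ on $N$ with $\theta(U)=1$ and $dr(U)=0$ on $W$. Define $V$ on $T^*N$ by
\[
\iota_V\go_\gs=\lambda+\pi^*\theta+dF,\qquad F(q,p)=-p(Z)+\tfrac12\,p(Z)\,p(U).
\]
This is a Liouville field for $\go_\gs$. In local coordinates it reads
\[
\dot q=-F_p,\qquad\dot p=p+\theta+F_q+\gs(F_p,\cdot).
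\]
By \eqref{e:glob} the terms of order zero in $\dot p$ cancel, and
\begin{equation}\label{e:V}
\begin{aligned}
\dot q&=Z+O(|p|),\\
\dot p&=p-p\circ DZ+\tfrac12\bigl(p(U)\,\theta+p(Z)\,\iota_U\gs\bigr)+O(|p|^2).
\end{aligned}
\end{equation}
So $V$ is tangent to the zero section. Dropping the error terms gives its linearization there, a fibrewise linear flow $\Phi_t$ on $T^*N$ covering $\phi_t$. The terms $p-p\circ DZ$ alone generate the flow $p\mapsto e^t\,p\circ(d\phi_t)^{-1}$.

We claim that $|\Phi_tp|\to\infty$ as $t\to\infty$ for every $p\ne0$, where $|\cdot|$ is an auxiliary metric. Over a zero of $Z$ we have $\dot p=p$, and the claim holds. Otherwise we may assume that $p$ lies over $W$. There $\iota_U\gs=-dr$, so the last linear term in \eqref{e:V} is
\[
\tfrac12\bigl(p(U)\,\theta-p(Z)\,dr\bigr).
\]
It takes values in the annihilator $E^\circ=\operatorname{span}(\theta,dr)$ of $E$. Hence $\Phi_t$ preserves $E^\circ$, and on the quotient $E^*$ it induces $p\mapsto e^t\,p\circ(d\phi_t|_E)^{-1}$. If $p\notin E^\circ$, then \eqref{e:E} shows that $|\Phi_tp|$ grows at least like $e^{t/2}$. If $p=\alpha\,\theta+\beta\,dr$, then $p(U)=\alpha$ and $p(Z)=\beta$. Since $\phi_t^*\theta=e^t\theta$ and $\phi_t^*dr=dr$, we obtain
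\[
\dot\alpha=\tfrac12\alpha,\qquad\dot\beta=\beta-\tfrac12\beta=\tfrac12\beta .
\]
This proves the claim.

\smallskip\noindent
{\bf Step 4. The metric.}
By the claim and compactness of the unit sphere bundle, there is $T_0$ such that every non-zero covector at least doubles its length at some time in $]0,T_0]$. Iterating, we get $|\Phi_tp|\ge C^{-1}2^{t/T_0}|p|$ for all $t\ge0$ and some $C$. Fix $T$ with $|\Phi_Tp|\ge2|p|$ for all $p$, and define
\[
H(q,p)=\frac12\int_0^T|\Phi_tp|^2\,dt .
\]
This is the kinetic energy of a smooth Riemannian metric on $N$. Its derivative along $\Phi_t$ is $\frac12(|\Phi_Tp|^2-|p|^2)\ge\frac32|p|^2$. By \eqref{e:V},
\[
dH(V)\ge\tfrac32|p|^2-O(|p|^3).
\]
Thus $V$ is transverse to $\{H=k\}$ for all sufficiently small $k>0$.

It remains to see that $c>0$. Choose a small disc $\Delta\subset N$ with $\int_\Delta\gs\ne0$. By Stokes' theorem, every primitive of $\gs$ on $\widetilde N$ has supremum norm at least $|\int_\Delta\gs|/\operatorname{length}(\pp\Delta)$. So $c>0$, and any sufficiently small $k_0$ has the required property.
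\proofend

\end{document}
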